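\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\sT}{\mathsf T}
\newcommand{\sd}{\widetilde\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\spn}{span}

\begin{document}
\title[Bernoulli geodesic flows on all closed manifolds]{A smooth Riemannian metric with Bernoulli geodesic flow on every closed manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

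\begin{abstract}
We prove that every closed connected smooth manifold of dimension at least two carries a $C^\infty$ Riemannian metric whose geodesic flow is Bernoulli for the Liouville measure. This answers a question of Burns and Gerber.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
For a closed Riemannian manifold $M$, we write $\varphi_t$ for the geodesic flow on the unit tangent bundle $\pi:T^1M\to M$, and $\mu$ for the Liouville measure. Ergodicity and the Bernoulli property always refer to $\mu$.

Negative curvature makes the flow ergodic, by work of Hopf \cite{Hop39} and Anosov \cite{Ano67}, and even Bernoulli \cite{OW73,Rat74}. It also makes the manifold aspherical. Donnay \cite{Don88} showed that a suitably shaped cap of positive curvature is compatible with hyperbolicity, and obtained an ergodic geodesic flow on $S^2$. Burns and Gerber \cite{BG89} found real analytic Bernoulli examples there, and Chen and Yang \cite{CY26} have recently found a positively curved one. The general problem is the following; see also \cite{BM21}.

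\begin{question}[{\cite[Question 0.1]{BG94}}]\label{Q}
Can every closed manifold of dimension at least two be given a Riemannian metric with ergodic geodesic flow, or with stronger stochastic properties?
\end{question}

Katok and Burns \cite{KB94} settled dimension three. Burns and Gerber \cite{BG94} treated products of manifolds of dimension at most three, by means of metrics of \emph{nearly nonpositive curvature}. The result closest to ours is that of Burns, Gedeon and Ruan \cite{BGR26}, who constructed Bernoulli geodesic flows on all products of spheres. They note that the question had remained open, in particular for $\mathbb{CP}^2$, although a solution had been reported in \cite[\S10.9]{Ber03}. We answer it in full.

\begin{thm}\label{thm:main}
Every closed connected smooth manifold of dimension $n\geq2$ admits a $C^\infty$ Riemannian metric of nearly nonpositive curvature whose geodesic flow is Bernoulli.
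\end{thm}

The theorem covers nonorientable manifolds, exotic smooth structures and manifolds with nonzero Pontryagin numbers. Our metrics are not real analytic.

\subsection*{Outline of the proof and plan of the paper}
Suppose first that $M$ is a surface cut into negatively curved right-angled polygons, three at each vertex. Each vertex is then a cone point of angle $3\pi/2$, and it can be replaced by a cap. In higher dimensions, we realize $M$ as the boundary of an $(n+1)$-manifold with right-angled, totally geodesic, nonpositively curved faces. We then remove the corners one family at a time, using only this two-dimensional model.

Without the condition on the angles, such a boundary is not hard to find. If $M$ is very large, then $M\times(0,\infty)$ is almost a hyperbolic half-space, and removing half-balls from it leaves a convex polyhedral boundary. To correct the angles, we attach to each face $G$ a product $G\times Y(N_G)$. Here $N_G$ is the normal cone of $G$, and $Y(N_G)$ is a nonpositively curved \emph{core} which has the cone $N_G$ at one vertex and is cut off at right angles. The main geometric point is that cores exist for all cones. We start from a hyperbolic polytope whose vertices inside the cone are hyperideal. Its remaining bad corners then have normal cones of smaller dimension, and induction applies.

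The resulting metric on $M$ is tiled by Riemannian products, and one tile is negatively curved. By a criterion of \cite{BG94}, it suffices to show that almost every geodesic enters this tile. The footpoints of a positive measure invariant set spread along unstable manifolds in the hyperbolic directions, and by a shearing argument in the other directions. Together these directions reach the negatively curved tile.

\begin{enumerate}
\item Section \ref{s:cores} constructs the cores.
\item Section \ref{s:review} recalls what we use from \cite{BG94} and from Pesin theory.
\item Section \ref{s:metric} constructs the metric, and Section \ref{s:dyn} proves Theorem \ref{thm:main}.
\item Appendices \ref{a:collar} and \ref{a:triangle} construct the polyhedral boundary and the two-dimensional model.
\end{enumerate}

Several ideas are borrowed. Caps and their products with other manifolds come from \cite{Don88,BG89,KB94,BG94}. Inserting products of faces with dual cells, and viewing the result in Minkowski space, is a form of grafting as in \cite{Mes07,Bon05}. The overall scheme is inspired by hyperbolization \cite{CD95,Ont20}, but it preserves the topology and uses no arithmetic lattices. The covering by balls in Lemma \ref{l:polytopes} resembles the protecting spheres of \cite{MMG01}, and the spectral projections in Appendix \ref{a:collar} resemble the manifold fitting of \cite{FIKLN}. Lemma \ref{l:neutral} parallels the description of neutral spaces for hard balls \cite{KSS91}, and Lemma \ref{l:unstable} adapts arguments of \cite{Woj85,KB94}. We do not use the recent results on ergodicity in nonpositive curvature \cite{LL26,RRW26}.

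\section{Polyhedral manifolds and cores}\label{s:cores}

\subsection{Straight polyhedral manifolds}
\begin{dfn}
A \emph{polyhedral manifold} $P$ is a Riemannian manifold with compact boundary and with corners modelled on convex polyhedral cones. Its \emph{faces} are the closures of the components of its strata, and its \emph{facets} are the faces of codimension one. The tangent cone at $x$ is denoted by $\cC_xP$. We call $P$ \emph{straight} if the outward unit normal of each facet extends locally to a vector field whose covariant derivative vanishes to infinite order along the facet.
\end{dfn}

Equivalently, in Fermi coordinates along a facet the metric is $dr^2+g_r$, where $g_r-g_0$ vanishes to infinite order at $r=0$. Thus the faces are totally geodesic, the angles between facets are constant, and $\exp_x$ maps a neighbourhood of $0$ in $\cC_xP$ onto a neighbourhood of $x$. Products of straight manifolds are straight. So are their faces, because the normal to a facet of a face is a constant linear combination of normals to facets of $P$. All faces occurring below will be embedded.

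Choose a smooth vector field near $\partial P$ that points strictly out of every facet. Its orbit space is a closed smooth manifold $\sd P$, the \emph{smoothed boundary}. Such vector fields form a convex set, so the diffeomorphism type of $\sd P$ is well defined. If $P$ has no corners, then $\sd P=\partial P$.

\begin{lem}\label{l:glue}
Glue finitely many straight polyhedral $m$-manifolds along faces by isometries. Suppose that at each point the glued tangent cones form, isometrically, a subdivision of a convex polyhedral cone in $\RR^m$. Then the result is a straight polyhedral manifold, whose smooth structure and metric restrict to those of the pieces.
\end{lem}
\begin{proof}
Fermi coordinates show that two pieces join smoothly across the interior of a common facet. At any point $x$, the exponential maps of the pieces combine into a chart, in which the metric is smooth on each cone of the subdivision. Along a wall, its jets from the two sides agree. Indeed, this holds if $x$ is interior to the corresponding facet, and the jets depend continuously on $x$. So the metric is smooth in the chart. The chart at a nearby point is the exponential map of this smooth metric, so the charts are compatible. Straightness holds on a dense subset of each facet, hence on all of it.
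\end{proof}

\begin{dfn}\label{d:tiling}
A \emph{negative atom} is a compact connected straight polyhedral manifold whose faces of dimension at least two (including the atom itself) have negative sectional curvature in their interiors. Intervals are examples. An \emph{atom} is either a negative atom or the triangle $\sT$ of Proposition \ref{p:triangle}. A \emph{cell} is a Riemannian product of atoms. A \emph{tiling} is a decomposition into finitely many embedded cells, glued along faces by products of isometries between the atoms of those faces.
\end{dfn}

\subsection{Grafting}
A \emph{family of cones} is a finite set $\cD$ of pointed convex polyhedral cones, closed under taking faces. The cones lie in a vector space with a symmetric bilinear form, which is positive definite on the span of each of them. If $F$ is a face of $D$, then $D/F$ denotes the orthogonal projection of $D$ to $F^\perp\cap\spn D$.

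\begin{dfn}\label{d:cores}
A \emph{system of cores} for $\cD$ assigns to each $D\in\cD$ a compact connected straight polyhedral manifold $Y(D)$ of dimension $\dim D$. For every face $F$ of $D$, it identifies $Y(F)$ with a face of $Y(D)$, in a transitive way. These are the \emph{side faces}; in particular $Y(\{0\})$ is a vertex $o$. The other facets are called \emph{outer}. We require the following, with all data compatible with passage to side faces.
\begin{itemize}
\item[(Y1)] Each $y\in Y(D)$ lies in a smallest side face $Y(F)$, and there is an isometry $\cC_yY(D)=\cC_yY(F)\times D/F$.
\item[(Y2)] For this $F$, the cone $\cC_yY(F)$ is an orthogonal product of lines and half-lines. The outer facets are coloured, and those through a common point have different colours.
\item[(Y3)] There is a function $h$, positive and smooth off $o$, and equal to the distance from $o$ near $o$. At each $y\ne o$, some vector tangent to $Y(F)$ increases $h$ and points strictly out of every outer facet through $y$.
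\end{itemize}
\end{dfn}

Let $P$ be a connected straight polyhedral manifold in which some facets are declared \emph{active}. Assume that active and inactive facets are orthogonal wherever they meet. Let $G$ range over $P$ and the components of intersections of active facets. Let $N_G$ be the cone spanned by the outward unit normals of the active facets containing $G$, so that $N_P=\{0\}$. If $G\subset G'$, then $N_{G'}$ is a face of $N_G$. Suppose that the $N_G$ are identified isometrically with members of $\cD$, respecting these inclusions. Given cores for $\cD$, put
\[
P^+=\bigcup_G G\times Y(N_G),
\]
where for $G\subset G'$ the two copies of $G\times Y(N_{G'})$ are identified.

\begin{lem}\label{l:graft}
The space $P^+$ is a straight polyhedral manifold, and $\sd P^+$ is diffeomorphic to $\sd P$. Let $(x,y)\in P^+$. If $G$ is smallest with $x\in G$, and $Y(N_{G'})$ is the smallest side face of $Y(N_G)$ containing $y$, then
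\begin{equation}\label{e:cone}
\cC_{(x,y)}P^+=\cC_xG\times\RR^{\dim G'-\dim G}\times\cC_yY(N_{G'}).
\end{equation}
\end{lem}
The facets of $P^+$ are therefore of two kinds. Some extend the inactive facets of $P$ and meet each other at the old angles. The rest come from outer facets of the cores, inherit their colours, and are orthogonal to all other facets.

\begin{proof}
The pieces through $(x,y)$ are indexed by the $G''$ with $G\subset G''\subset G'$. Write $\cC_xG''=\cC_xG\times C_{G''}$. By (Y1), the tangent cone of such a piece is
\[
\cC_xG\times\bigl(C_{G''}\times N_{G''}/N_{G'}\bigr)\times\cC_yY(N_{G'}).
\]
Here $C_{G''}$ runs over the faces of $C_{G'}$, and $N_{G''}/N_{G'}$ is the normal cone of $C_{G'}$ along that face. Nearest-point projection to $C_{G'}$ shows that the bracketed products subdivide $\spn C_{G'}$. This proves \eqref{e:cone}, and Lemma \ref{l:glue} applies.

Put $h(x,y)=h(y)$. We seek a smooth vector field near $\partial P\cup(P^+\setminus P)$ that points strictly out of all facets of $P$ and of $P^+$, and increases $h$ at a definite rate in each attached piece. These conditions are convex, so it suffices to satisfy them locally. If $y\neq o$, take the vector from (Y3), which is tangent to all pieces through $(x,y)$. Add a small vector tangent to $G$ that points out of the inactive facets. Near a point of $\partial P$, any vector pointing strictly out of the facets of $P$ will do, since it has positive product with every unit vector of $N_G$. Each orbit of the resulting field crosses $\partial P$ once and $\partial P^+$ once. Hence the smoothed boundaries agree.
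\end{proof}

\subsection{Straightening hyperbolic polyhedra}\label{ss:straighten}
Let $\HH^m\subset\RR^{m,1}$ be the hyperboloid, and put $t(z)=\sqrt{-\ip zz}$ on the future cone. For $X\subset\HH^m$ write $\widehat X=\RR_{>0}X$. Let $\cP$ be a convex polyhedron bounded by finitely many hyperplanes $H_i$, with outward unit normals $e_i$. For a face $G$, possibly $\cP$ itself, let $E_G$ be the span of the normals of the facets containing $G$. Let $z_G$ be the projection of $z$ to $E_G^\perp$, and put $t_G(z)=t(z_G)$. This function is invariant under translation by $E_G$. Moreover $t_G=t\cosh d_G$, where $d_G$ is the distance from $z/t(z)$ to the hyperbolic subspace spanned by $G$. Differentiation gives
\begin{equation}\label{e:hess}
\nabla t_G=-z_G/t_G,\qquad -\Hess t_G(a,a)=|p_Ga|^2/t_G,
\end{equation}
where $p_G$ is the projection onto the spacelike subspace $(\RR z+E_G)^\perp$.

Consider a set $\cG$ of faces containing $\cP$, a subset $U\subset\HH^m$, and constants $c,C>0$ with the following property.
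\begin{itemize}
\item[$(*)$] If $z\in U\cap H_i$, $G\in\cG$, $G\not\subset H_i$ and $d_G(z)<c$, then some $G'\in\cG$ has $\dim G'<\dim G$ and $d_{G'}(z)\leq Cd_G(z)$.
\end{itemize}
For $\theta>0$ put $\theta_j=\theta(3C^2+3)^{-j}$, $\theta_*=\theta_{m+1}$ and $u_G=\log t_G-\theta_{\dim G}$. Call $G\in\cG$ \emph{competitive} at $z$ if $u_G(z)\leq\theta_*+\min_{G'\in\cG}u_{G'}(z)$. Take independent random variables $\omega_G$ with the same smooth density, supported in $[0,\theta_*]$, and define
\[
\Psi_\theta=\mathbb E\Bigl[\min_{G\in\cG}e^{u_G+\omega_G}\Bigr],\qquad
\phi_G=\mathbb P\bigl[G\text{ attains this minimum}\bigr].
\]
These functions are smooth, and near any point they involve only the faces competitive there. The $\phi_G$ form a partition of unity, homogeneous of degree zero. The function $\Psi_\theta$ is a concave nondecreasing function of the $t_G$, homogeneous of degree one.

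\begin{lem}\label{l:select}
Let $\theta$ be small in terms of $c$. A competitive face $G$ satisfies $d_G^2\leq5\theta_{\dim G}$. At a point of $U\cap H_i$, every competitive face lies in $H_i$. Near such a point, $\Psi_\theta$ and all $\phi_G$ are therefore invariant under translation along $e_i$.
\end{lem}
\begin{proof}
Comparison with $u_\cP$ gives $\log\cosh d_G\leq2\theta_{\dim G}$, which implies the first claim. Suppose that $G\not\subset H_i$ is competitive at a point of $U\cap H_i$. The face $G'$ given by $(*)$ satisfies
\[
u_{G'}-\log t\leq3C^2\theta_{\dim G}-\theta_{\dim G'}\leq-3\theta_{\dim G}<u_G-\log t-\theta_*,
\]
a contradiction.
\end{proof}

A submanifold $X\subset\HH^m$ is \emph{cylindrical along} $\cP$ if, near each point of $X\cap\cP\cap H_i$, the cone $\widehat X$ is invariant under translation along $e_i$. Then $X$ is orthogonal to the faces of $\cP$, and $X\cap\cP$ is a manifold with corners.

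\begin{lem}\label{l:straighten}
Let $P=X\cap\cP$ in one of the following two cases.
\begin{itemize}
\item $X=\HH^m$ and $\cP$ is compact.
\item $X$ is cylindrical along $\cP$, its second fundamental form has norm at most $1/10$, and $X\cap\partial\cP$ is compact. Here we shrink $P$ to a small neighbourhood of its boundary.
\end{itemize}
Then $P$ projects radially and diffeomorphically onto a spacelike straight polyhedral manifold $P^\flat\subset\RR^{m,1}$ with outward unit normals $e_i$. The compact faces of $P^\flat$ are negative atoms. For finitely many compact polytopes, one can arrange that $F^\flat$ is a face of $P^\flat$ whenever $F$ is a face of $P$.
\end{lem}
\begin{proof}
Let $U=P$, and let $\cG$ consist of the faces meeting $X$. Property $(*)$ holds with $G'=G\cap H_i$. Indeed, by compactness a point $z\in P\cap H_i$ with $d_G(z)$ small is close to $X\cap G'$, and the estimate is Hoffman's error bound for linear inequalities \cite{Hof52}, applied in the Klein model. Take small $\theta^{(k)}\to0$, and put
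\[
\Psi=\sum_ka_k\Psi_{\theta^{(k)}},\qquad P^\flat=\widehat P\cap\{\Psi=1\}.
\]
Here the $a_k>0$ have sum $1$ and decay so fast that the series converges in $C^\infty$.

By Lemma \ref{l:select}, $\partial_{e_i}\Psi$ vanishes to infinite order along the $i$th facet. So the constant vector $e_i$ is tangent to $P^\flat$ to infinite order there, and its tangential part shows that $P^\flat$ is straight. On a face $F$, only faces of $F$ are competitive. Using the same constants for all the given polytopes, we obtain the last assertion.

It remains to estimate the curvature. At $z\in P^\flat$, the chain rule and concavity give
\[
-\nabla\Psi=\sum\lambda_G\,z_G/t_G,\qquad-\Hess\Psi(a,a)\geq\sum\lambda_G|p_Ga|^2/t_G,
\]
with $\lambda_G\geq0$. The sums run over the faces that are competitive for some $k$. For these faces $t_G$ is close to $1$, $z_G$ is close to $z$, and $\widehat X$ is invariant along $E_G$ near $z$. Thus $\nabla\Psi$ is timelike and tangent to $\widehat X$. Let $p$ be the projection onto $(\RR z+\sum E_G)^\perp$. The second fundamental form $b=-\Hess\Psi/|\nabla\Psi|$ of $\{\Psi=1\}$ satisfies $b(a,a)\geq\frac12|pa|^2$. The second fundamental form $B$ of $\widehat X$ annihilates $z$ and these $E_G$, so
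\[
|B(a,a)|\leq\tfrac15|pa|^2\leq\tfrac25b(a,a).
\]
In a tangent plane of $P^\flat$, choose an orthonormal basis $a,a'$ with $b(a,a')=0$. By the Gauss equation its curvature is
\[
\ip{B(a,a)}{B(a',a')}-|B(a,a')|^2-b(a,a)b(a',a')\leq-\tfrac12b(a,a)b(a',a').
\]
If $z$ is in the relative interior of a face $F$, then for large $k$ only $F$ is competitive. Hence $\lambda_F>0$, and $b$ is positive definite on the tangent space of that face. The face is therefore negatively curved at $z$.
\end{proof}

\subsection{Existence of cores}
\begin{lem}\label{l:polytopes}
Let $\cD$ be a family of cones of dimension at most $k$, where $k\geq1$. There are $\rho>0$ and polytopes $P(D)\subset D$, for $D\in\cD$, with the following properties. Each $P(D)$ is a neighbourhood of $0$ in $D$ and is compact in the Klein ball $\{|x|<\rho\}$, and $P(D)\cap F=P(F)$ for each face $F$ of $D$. Its facets are of three types: \emph{side} facets, which lie in $\partial D$, \emph{truncation} facets and \emph{base} facets. In the hyperbolic metric:
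\begin{enumerate}
\item each truncation facet is disjoint from the side facets and from the other truncation facets;
\item base facets are orthogonal to the side and truncation facets that they meet;
\item the normals of the base facets through any point span a space of dimension at most $k-1$.
\end{enumerate}
\end{lem}
\begin{proof}
For each $F\in\cD$ with $1\leq\dim F<k$, we choose a radius $r_F\in(0,\pi/2)$ and a finite set $Z_F$ of unit vectors in the relative interior of $F$. In the unit sphere of any $D$ having $F$ as a face, consider the balls of radius $r_F$ centred on $Z_F$. We require:
\begin{itemize}
\item[(a)] the closed balls of $F$ meet only faces of $D$ that contain $F$;
\item[(b)] if closed balls of $F$ and $F'$ meet, then $F\subset F'$ or $F'\subset F$;
\item[(c)] the open balls of the faces of $F$, including $F$, cover the unit sphere of $F$.
\end{itemize}
We proceed by induction on $\dim F$. The unit vectors of $F$ not yet covered form a compact subset $K_F$ of its relative interior. This set misses the faces not containing $F$, and the sets $K_{F'}$ of the other faces of the same dimension. By (a), it also misses the closed balls of the lower-dimensional faces not contained in $F$. So we may cover $K_F$ by sufficiently small balls centred on it.

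Now put
\[
P_0(D)=\{x\in D:|x|\leq1,\ \ip xq\leq\cos r_F\text{ for all faces }F\text{ of }D\text{ and all }q\in Z_F\}.
\]
If $x\in D$, $|x|\le1$ and $\ip xq\geq\cos r_F$, then $x/|x|$ lies in the closed ball about $q$. So (a) gives $P_0(D)\cap F=P_0(F)$. It also shows that if the hyperplane $\ip xq=\cos r_F$ meets a face of $D$ within $P_0(D)$, then $q$ lies in that face. The hyperplane is then orthogonal to that face in every Klein ball centred at $0$. If $\dim D<k$, then by (c) the set $P_0(D)$ is a polytope in the open unit ball. In this case we put $P(D)=P_0(D)$, with no truncation facets.

Let $\dim D=k$. At a point of $\operatorname{int}D$ with $|x|<1$, the constraints that hold with equality belong to a chain of proper faces, by (b). Their vectors $q$ do not span $\spn D$, so the point is not extreme. Every extreme point of $P_0(D)$ thus lies either on $\partial D$ inside the open unit ball, or on the unit sphere inside $\operatorname{int}D$.

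Choose a polytope in the open unit ball whose interior contains $P_0(D)\cap\partial D$, and intersect it with $P_0(D)$. Write each vertex of the intersection as a convex combination of extreme points of $P_0(D)$. Let $P_1$ be the convex hull of the finitely many extreme points used. Then $P_1\subset P_0(D)$, and the two sets agree near $\partial D$. For $\rho<1$ close to $1$, put
\[
P(D)=\{x\in P_1:\ip xu\leq\rho^2\text{ for every vertex }u\text{ of }P_1\text{ with }|u|=1\}.
\]
The new facets are the truncation facets, and the other facets not in $\partial D$ are the base facets. Each cut is close to its vertex $u$, which gives (1). The new vertices satisfy $|x|^2=1-2(1-\rho^2)+O((1-\rho^2)^2)<\rho^2$, so $P(D)$ is compact in the Klein ball. The cutting hyperplane is the polar of $u$, so it is orthogonal to all hyperplanes through $u$. This completes (2). Finally, each vertex of $P(D)$ lies on a side or truncation facet, so (3) follows from (2).
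\end{proof}

\begin{prop}\label{p:cores}
Every family of cones has a system of contractible cores which are tiled by products of negative atoms, compatibly with passage to side faces.
\end{prop}
\begin{proof}
We use induction on the maximal dimension $k$; the case $k=0$ is trivial. Take the polytopes of Lemma \ref{l:polytopes}, embed them in the hyperboloid by $x\mapsto(x,\rho)/\sqrt{\rho^2-|x|^2}$, and apply Lemma \ref{l:straighten}. This leaves their normal vectors unchanged. Declare the base facets active. The cones $N_G$ of all these polytopes form a family in the original vector space with one timelike direction added. By (3) they have dimension at most $k-1$, so they have cores $Y'$ by induction. Define
\[
Y(D)=(P(D)^\flat)^+=\bigcup_GG\times Y'(N_G).
\]
This is a straight polyhedral manifold tiled by products of negative atoms. In particular it has nonpositive curvature.

Let $F$ be the smallest face of $D$ containing a point $x\in P(D)$. By (1) and (2), the tangent cone of $P(D)^\flat$ at $x$ is $\cC_xP(F)^\flat\times D/F$. The base facets through $x$ come from the first factor, with the same normals. Hence $Y(F)$ is a face of $Y(D)$, and \eqref{e:cone} gives (Y1) and (Y2). Here we give the extended truncation facets one new colour.

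The cores $Y'$ are simply connected and nonpositively curved, with convex corners and totally geodesic faces. They are therefore CAT(0) \cite[Theorem II.4.1]{BH99}, and their side faces are convex. Contracting them to $o$ along geodesics retracts $Y(D)$ onto $P(D)^\flat$. So $Y(D)$ is contractible, and it too is CAT(0). The function $h=d(o,\cdot)$ is thus smooth off $o$, and its gradient is tangent to the side faces. A geodesic from $o$ tangent to an outer facet would lie in that facet all the way back to $o$, which is impossible by (Y1). This proves (Y3).
\end{proof}

\section{Nearly nonpositive curvature and unstable manifolds}\label{s:review}
The following notions are from \cite[Section 5]{BG94}; they are also reviewed in \cite[Section 3]{BGR26}. A \emph{cap} is a rotationally symmetric disc bounded by a closed geodesic. Its curvature is positive inside, zero on the boundary, and nonincreasing in the radius. An \emph{extended cap} is a larger rotationally symmetric disc that is negatively curved outside the closed cap. A manifold has \emph{nearly nonpositive curvature} if it is locally a product of extended caps and a manifold of nonpositive curvature.

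To a Jacobi field $J$ along a geodesic in such a manifold, Burns and Gerber attach a function $f(J,t)$, quadratic in $J$. It is the sum of the corresponding functions of the local factors. In a nonpositively curved factor it equals $\ip{J(t)}{J'(t)}$. During a passage through a cap, it interpolates linearly between the values of $\ip J{J'}$ at entry and exit. The \emph{rank} of the geodesic is the dimension of the space of $J$ for which $f(J,\cdot)$ is constant.

\begin{thm}[Burns--Gerber]\label{t:BG}
Let $M$ be closed, of dimension at least two and of nearly nonpositive curvature.
\begin{enumerate}
\item The function $f(J,\cdot)$ is nondecreasing, and so is the contribution of each local factor \cite[Lemma 5.12]{BG94}.
\item A geodesic through a point where all sectional curvatures are negative has rank one \cite[Lemma 5.18]{BG94}.
\item If the set of rank one unit vectors is connected and has full measure, then the geodesic flow is Bernoulli \cite[Theorem 5.17]{BG94}.
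\end{enumerate}
\end{thm}
As observed in \cite{BGR26}, in (3) it suffices to find a connected full measure set of rank one vectors, since such a set is dense.

We identify tangent vectors to $T^1M$ with Jacobi fields. Let $E^u(v)$ be the sum of the Oseledets subspaces with positive exponent. We use the following standard facts, which allow zero exponents \cite{Pes77,PS89,BP07}.

\begin{fact}\label{f:pesin}
For almost every $v$, the vectors whose backward orbits converge exponentially to that of $v$ form a smooth immersed manifold $W^u(v)$, tangent to $E^u(v)$. Its tangent vectors are contracted exponentially in negative time. On compact sets of measure arbitrarily close to $1$, the manifolds $W^u(v)$ contain discs about $v$ of uniform size that vary continuously in the $C^1$ topology. A given null set meets almost every $W^u(v)$ in a set of leaf volume zero. Consequently, if $A$ is invariant and measurable, then for almost every $v\in A$ almost every point of $W^u(v)$ lies in $A$.
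\end{fact}

\section{Construction of the metric}\label{s:metric}
Fix a closed connected manifold $M$ of dimension $n\geq2$. We need two ingredients, which are constructed in the appendices.

\begin{prop}\label{p:collar}
There are a convex polyhedron $\cP\subset\HH^m$ and an $(n+1)$-dimensional submanifold $X$, as in the second case of Lemma \ref{l:straighten}, such that $\sd(X\cap\cP)$ is diffeomorphic to $M$.
\end{prop}

\begin{prop}\label{p:triangle}
There is a straight polyhedral surface $\sT$, diffeomorphic to a triangle and with three right angles, whose interior contains an extended cap $O$ with cap $O'$, such that:
\begin{enumerate}
\item the curvature is negative on $\operatorname{int}\sT\setminus\overline{O'}$;
\item if a geodesic meets $\overline{O'}$ and is not tangent to $\partial O'$, then its passage through $O$ takes a bounded time interval $I'$. The part of this passage in $\overline{O'}$ is a concentric interval $I$, and $|I'|\geq2n|I|$.
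\end{enumerate}
\end{prop}

Choose a vertex $o$ of $\sT$. Then $\sT$, the two sides through $o$, and $o$ form a system of cores for the faces of the quadrant $[0,\infty)^2$. The third side is the only outer facet. For (Y3), identify $\sT$ with a Euclidean right triangle by a diffeomorphism that is given by normal coordinates near $o$, and use the Euclidean distance from $o$.

\begin{thm}\label{t:tiling}
The manifold $M$ admits a smooth Riemannian metric with a tiling in which some $n$-dimensional cell is a single negative atom.
\end{thm}
\begin{proof}
Let $W_0=(X\cap\cP)^\flat$, and declare all its facets active. Its normal cones form a family in $\RR^{m,1}$. Form $W_1=W_0^+$ with the cores of Proposition \ref{p:cores}. By Lemma \ref{l:graft}, the facets of $W_1$ are mutually orthogonal and coloured, and facets of the same colour are disjoint.

Suppose that $W_j$ has these properties and uses at least two colours. Declare the facets of two of the colours active, and identify their normals with the two coordinate vectors of $\RR^2$. Form $W_{j+1}=W_j^+$ with the cores given by $\sT$. The two colours are replaced by the single colour of the third side of $\sT$. After finitely many steps only one colour remains, and we obtain a manifold $W$ without corners. By Lemma \ref{l:graft} and Proposition \ref{p:collar}, $\partial W$ is diffeomorphic to $M$. We give $M$ the induced metric.

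Each step attaches products of cells with cells, glued factor by factor. So every $\partial W_j$ is tiled, with its faces being unions of faces of cells. A facet of $W_0$ is an $n$-dimensional negative atom. At each step it either stays in the boundary or is replaced by its product with an endpoint of an interval. It therefore appears as a cell of $\partial W$.
\end{proof}

This metric has nearly nonpositive curvature. Indeed, suppose that a point lies in a cell $\sT\times Q$, with first coordinate in $\operatorname{int}\sT$. Since $\sT$ is not a proper face of any atom, it is a factor of every cell containing the point, and the gluing maps respect this factor. So the point has a neighbourhood isometric to a product $\operatorname{int}\sT\times U$. After splitting off all such factors, the remaining one has nonpositive curvature.

\section{The Bernoulli property of the geodesic flow}\label{s:dyn}
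Throughout this section $M$ carries the metric and the tiling of Theorem \ref{t:tiling}. The word \emph{cell} now means an $n$-dimensional cell. Let $M_0$ be the set of points none of whose $\sT$-coordinates lies in $\overline{O'}$. On $M_0$ we have $f=\ip J{J'}$. This set is open. It is connected, since it meets each cell in a connected set and meets every facet.

\subsection{Generic geodesics and their splittings}
Call a geodesic \emph{generic} if:
\begin{itemize}
\item it avoids the faces of codimension at least two and crosses facets transversally;
\item its velocity has a nonzero component in every positive-dimensional atom of every cell and facet that it meets;
\item its $\sT$-components are never tangent to $\partial O'$.
\end{itemize}
Almost every geodesic is generic. Since faces are totally geodesic, a generic geodesic crosses only finitely many facets in bounded time.

\begin{lem}\label{l:visit}
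Every generic geodesic meets $M_0$. Hence almost every geodesic returns to $M_0$ at arbitrarily large positive and negative times.
\end{lem}
\begin{proof}
Otherwise $\RR$ is covered by the intervals $I$ of Proposition \ref{p:triangle}(2). A cell has at most $n/2$ factors $\sT$, so each time lies in at most $n/2$ of the corresponding intervals $I'$. If $I$ meets $[-L,L]$ and $0\notin I'$, then $I'\subset[-3L,3L]$, because $|I'|\geq4|I|$. For large $L$ the same inclusion holds for the finitely many $I'$ that contain $0$. The intervals $I$ meeting $[-L,L]$ thus have total length at most $\frac1{2n}\cdot\frac n2\cdot6L<2L$, a contradiction. The second claim follows from Poincar\'e recurrence.
\end{proof}

An orthogonal projection of a tangent space is \emph{admissible} for a cell if it is the projection onto the product of some of the atoms of that cell. A \emph{splitting} along a geodesic $c$ is a parallel field of projections that is admissible for every cell met by $c$. Along a generic geodesic the splittings form a finite Boolean algebra. Let $P_1,\dots,P_k$ be its minimal nonzero elements. For $v=c'(0)$, let $N(v)$ be the span of the mutually orthogonal nonzero vectors $P_iv$.

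\begin{lem}\label{l:neutral}
Along a generic geodesic $c$, the function $f(J,\cdot)$ is constant if and only if $J$ is a constant linear combination of the parallel fields $P_ic'$.
\end{lem}
\begin{proof}
Such combinations are parallel Jacobi fields with $f=0$. Conversely, suppose that $f$ is constant. By Theorem \ref{t:BG}(1), so is the contribution of each atom. In a negative atom, the identity $\ip J{J'}'=|J'|^2-\ip{R(J,c')c'}J$ shows that the component of $J$ is a constant multiple of the component of $c'$. The same holds in a factor $\sT$. Indeed, this factor persists until the $\sT$-component of $c$ reaches $\partial\sT$, and during its lifetime that component passes through negative curvature. So in each cell $J=Lc'$, where $L$ is a constant scalar on each atom.

At a facet, the normal line and the atoms of the facet give a common refinement of the decompositions of the two adjacent cells. The velocity has a nonzero component in each summand, so the operators $L$ from the two sides agree. Thus $L$ is parallel along $c$, and its spectral projections are splittings.
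\end{proof}

\subsection{Shearing along a splitting}
Let $A\subset T^1M$ be an invariant measurable set of positive measure. Define the closed set
\[
K=\pi\bigl(\operatorname{supp}(\mu|_A)\bigr)\subset M.
\]

\begin{lem}\label{l:shear}
For almost every $v\in A$ and every splitting $P$ along its geodesic, the complete geodesic with initial vector $Pv$ lies in $K$.
\end{lem}
\begin{proof}
Let $\Omega$ be the space of pairs $(v,P)$, where $v\in TM$ is a nonzero vector based in the interior of a cell and $P$ is admissible. Give each of its finitely many sheets the Liouville volume $m$ of $TM$. Let $Z\subset\Omega$ consist of the pairs for which $v$ is generic, $v/|v|\in A$, and $P$ extends to a splitting along the geodesic of $v$. Let $Z_1$ be the part of $Z$ where $1\leq|v|\leq2$. The geodesic flow acts on $Z_1$ and preserves its finite measure.

Put $D_\eps(v,P)=(v+\eps Pv,P)$. Let $S_s(v,P)$ be obtained by parallel transport of $(v,P)$, for time $s$, along the geodesic with initial vector $Pv$. We define $S_s$ as long as this path avoids faces of codimension at least two, crosses facets transversally, and keeps $P$ admissible. We will show that $S_s$ preserves $Z_1$ up to null sets.

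\emph{Step 1: product charts.}
For $p\in M$, choose a small normal ball $U_p$ such that every cell meeting $U_p$ contains $p$ and is a convex cone in normal coordinates. For an orthogonal projection $P_0$ of $T_pM$, let $\bar g$ be the product of the restrictions of $\exp_p^*g$ to $\operatorname{im}P_0$ and $\ker P_0$. We take $U_p$ so small that $\bar g$ and $g$ are $2$-bi-Lipschitz. On any cell for which $P_0$ is admissible, $\bar g=g$ and the two product structures agree.

Suppose that a geodesic segment in $U_p$ crosses facets transversally and carries a splitting $P$. Radial transport to $p$ shows that $P$ is induced by the same $P_0$ in all the cells crossed. The segment is therefore a $\bar g$-geodesic. It also follows that $S_s$ is locally the geodesic flow of one factor of a Riemannian product, so it preserves $m$ where defined.

Choose $\delta_1$ so that each ball of radius $10\delta_1$ lies in some $U_p$. Choose $\delta_2<\delta_1$ so that any two cells meeting a ball of radius $\delta_2$ have a common point within $\delta_1$ of its centre. Let $x\in Q_1\times Q_2$ and $x'\in Q_1'\times Q_2'$ be points of two cells with $d(x,x')<\delta_2$, and let $P,P'$ be the projections onto the first factors. Choose a common point $q=(q_1,q_2)=(q_1',q_2')$ within $\delta_1$ of $x$. In any $U_p$ containing $B(x,5\delta_1)$, the statement
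\begin{equation}\label{e:align}
P,P'\text{ are induced by the same }P_0,\text{ and }x,x'\text{ have the same first coordinate}
\end{equation}
is equivalent to saying that $P=P'$ at $q$ and that $(x_1,q_2)$ and $(x_1',q_2')$ are the same point of $M$. Hence \eqref{e:align} does not depend on the chart.

\emph{Step 2: the shear.}
Fix $|s|\leq\delta_2/10$ and $0<\eps<1$, and put $\tau=s/\eps$. Suppose that $z\in Z_1$ and $D_\eps z\in Z$, and let $c$ and $c^\eps$ be their geodesics. We claim the following for every $t$ between $0$ and $\tau$. In any chart containing $B(c(t),10\delta_1)$, the two splittings are induced by the same $P_0$. Moreover, if $c=(a,b)$ in this chart, then
\begin{equation}\label{e:shear}
c^\eps(t')=\bigl(a((1+\eps)t'),\,b(t')\bigr)\qquad\text{for }t'\text{ near }t.
\end{equation}
This is clear for $t=0$. If it holds at $t$, then in the same chart it holds for $|t'-t|\leq\delta_1/2$, since both sides are $\bar g$-geodesics. Now \eqref{e:shear} says that $c^\eps(t')$ has the same first coordinate as $c((1+\eps)t')$ and the same second coordinate as $c(t')$. For $|t'|\leq|\tau|$ these three points are within $\delta_2$ of one another. By Step 1, applied to $P$ and to $1-P$, the identity passes to the next chart. This proves the claim. At $t=\tau$ it gives
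\[
\varphi_\tau D_\eps z=D_\eps S_s\varphi_\tau z
\]
whenever the right side is defined. Since $\varphi_\tau$ preserves $Z$ and $m$,
\[
m\{y\in Z_1:S_sy\text{ is defined and }D_\eps S_sy\notin Z\}\leq m\{z\in Z_1:D_\eps z\notin Z\}.
\]
As $\eps\to0$, we have $1_Z\circ D_\eps\to1_Z$ locally in $L^1$. Hence $S_sy\in Z_1$ for almost every $y\in Z_1$ at which $S_s$ is defined. By iteration this holds for every $s$.

\emph{Step 3: the shift is complete.}
By Fubini's theorem, almost every $y\in Z_1$ has $S_sy\in Z$, with footpoint in $K$, for almost every $s$ in the maximal interval of definition. Suppose that this interval has a finite endpoint $s_0$. Outside a null set of $y$, the reason is that the path crosses the interior of a facet transversally, and $P$ is not admissible for the next cell. The path moves only in the factor $\operatorname{im}P$, so the normal $\nu$ of this facet lies in $\operatorname{im}P$. Thus $\ip v\nu=\ip{Pv}\nu\neq0$. For $s$ near $s_0$, the geodesic of $S_sy$ therefore crosses the same facet, which contradicts $S_sy\in Z$. So the interval is $\RR$. Since $K$ is closed, it contains the whole path.
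\end{proof}

\subsection{Unstable manifolds}
\begin{lem}\label{l:unstable}
The following hold for almost every $v$ based in $M_0$.
\begin{enumerate}
\item The form $\ip{J(0)}{J'(0)}$ is positive definite on $E^u(v)$, and $d\pi$ maps $E^u(v)$ isomorphically onto $N(v)^\perp$.
\item Over each compact subset of $M_0$, the tangent vectors $\xi$ of $W^u(v)$ satisfy $|\xi|\leq C|d\pi\,\xi|$.
\item A $C^1$ curve $\sigma:[0,1)\to W^u(v)$ of finite length, starting at $v$ and lying over a compact subset of $M_0$, is relatively compact in the intrinsic topology of $W^u(v)$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $H(v)$ be the space of Jacobi fields with $J(0),J'(0)\perp N(v)$. The product of a Jacobi field with a parallel Jacobi field is affine in $t$. Hence $H$ is invariant and contains $E^u$. It is symplectic, of dimension $2(n-k)$, where $k=\dim N(v)$.

By Lemma \ref{l:neutral}, $f(J,\cdot)$ is nonconstant for every nonzero $J\in H(v)$. By monotonicity and Lemma \ref{l:visit}, there are times $a<0<b$ at which the geodesic is in $M_0$ and such that $f(J,b)-f(J,a)$ is positive definite on $H(v)$. So for some $\kappa>0$,
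\[
f(J,b)-f(J,a)\geq\kappa\bigl(|f(J,a)|+|f(J,b)|\bigr)\qquad\text{for all }J\in H(v).
\]
By Birkhoff's theorem, almost every orbit passes with positive frequency, in both time directions, through such windows with bounded $b-a$ and $1/\kappa$. At their endpoints $|f|\leq|J||J'|$. Therefore $J$ grows exponentially in positive time if $f$ is somewhere positive, and in negative time if $f$ is somewhere negative. So $H$ has no zero exponents, and by symplectic symmetry $\dim E^u=n-k$.

For $J\in E^u$, the function $f$ tends to $0$ along the past visits to $M_0$. It increases strictly across each window, so $f(J,0)>0$ when $J\ne0$. In particular $J(0)\neq0$, and (1) follows by counting dimensions.

(2) Let $J$ be tangent to $W^u(v)$ at $w$. The backward orbit of $v$ returns to a compact subset of $M_0$, and that of $w$ is asymptotic to it. As above, $f(J,\cdot)\geq0$. Choose a small $\delta$ so that geodesics starting in the given compact set stay in $M_0$ for times in $[-\delta,0]$. Then $|J|$ is nondecreasing on this interval. A Jacobi field on a short interval is controlled by its end values, so $|J'(0)|\leq C(|J(0)|+|J(-\delta)|)\leq2C|J(0)|$.

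(3) By (1), Fact \ref{f:pesin} and recurrence, there are $r>0$ and $t_j\to\infty$ with the following property. The closed $r$-ball about $\varphi_{-t_j}v$ in its unstable manifold is compact, lies over $M_0$, and its tangent vectors satisfy $\ip J{J'}\geq r^2(|J|^2+|J'|^2)$. Let $J_s=\sigma'(s)$. If $\varphi_{-t_j}\sigma$ leaves this ball, first at the parameter $s_j$, then
\[
r^2\leq\int_0^{s_j}\sqrt{f(J_s,-t_j)}\,ds.
\]
Extend the integrand by zero to $[0,1)$. It is at most $\sqrt{f(J_s,0)}\leq|\sigma'(s)|$, by monotonicity. It is also at most $|d\varphi_{-t_j}\sigma'(s)|$, which tends to zero. By dominated convergence, the curve $\varphi_{-t_j}\sigma$ stays in the ball for large $j$.
\end{proof}

\begin{prop}\label{p:spread}
For every invariant set $A$ of positive measure, $K$ contains $M_0$.
\end{prop}
\begin{proof}
By Lemma \ref{l:visit}, $K$ meets the connected set $M_0$. Suppose that it does not contain $M_0$. Choose $x\in M_0\setminus K$ so close to $K$ that, with $d=d(x,K)$, the closed ball of radius $4d$ about $x$ is a normal ball in $M_0$. Put $\rho=d(x,\cdot)$.

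Let $\gamma$ be a unit speed geodesic in $K$ with $\rho(\gamma(0))<d+\eps$, where $\eps<d$. On $[-d,d]$, the function $\rho\circ\gamma$ is at least $d$ and has bounded second derivative. So $|(\rho\circ\gamma)'(0)|\leq1/(2n)$ if $\eps$ is small enough; fix such an $\eps$. By Lemma \ref{l:shear}, for almost every $w\in A$ with $\rho(\pi w)<d+\eps$, the component of $\nabla\rho$ in $N(w)$ has norm at most $1/2$. By Lemma \ref{l:unstable}(1), its component in $d\pi(E^u(w))$ then has norm at least $1/2$.

The vectors $v\in A$ with $\rho(\pi v)<d+\eps$ have positive measure, by the definition of $K$. Choose a typical one. By Fact \ref{f:pesin} and continuity, $W^u(v)$ lies over $K$. For the same reasons, on the part of $W^u(v)$ where $\rho\circ\pi<d+\eps$, the gradient of $\rho\circ\pi$ has norm at least $1/2$ in the metric pulled back by $\pi$. Starting from $v$, descend this gradient at unit speed. The curve stays over a compact ball in $M_0$, so by Lemma \ref{l:unstable}(2) and (3) it is defined for all positive times. Along it, $\rho\circ\pi$ decreases at rate at least $1/2$. This contradicts $\rho\geq d$ on $K$.
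\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $B\subset M_0$ be the interior of the cell that is a single negative atom, and put
\[
\mathcal R=\bigcup_{t\in\RR}\varphi_t(T^1B).
\]
This set is open and invariant. It is connected, because $T^1B$ is connected for $n\geq2$. It consists of rank one vectors by Theorem \ref{t:BG}(2). Its complement $A$ is closed and invariant, and contains no vector based in $B$. By Proposition \ref{p:spread}, $\mu(A)=0$. Theorem \ref{t:BG}(3) now shows that the geodesic flow is Bernoulli.\qed

\appendix
\section{The polyhedral boundary}\label{a:collar}
We prove Proposition \ref{p:collar}. Embed $M$ in $\RR^N$, and let $M_\lambda=\lambda M$ for large $\lambda$. Use the half-space model $\HH^{N+1}=\{(x,h):h>0\}$, and put $X_\lambda=M_\lambda\times(0,\infty)$. Choose a maximal $1$-separated set $\{p_i\}$ in $M_\lambda$. For numbers $a_i\in[2,3]$, define
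\[
\ell_i(x)=a_i-|x-p_i|^2,\qquad\cP=\{(x,h):h^2\geq\ell_i(x)\text{ for all }i\}.
\]
This is a convex polyhedron bounded by hemispheres $H_i$. On $M_\lambda$ we have $1\leq\max_i\ell_i\leq3$, and $S=X_\lambda\cap\partial\cP$ is the graph of $\sqrt{\max_i\ell_i}$. All constants below are independent of $\lambda$.

\emph{Step 1: general position.}
We claim that there are $\eta>0$ and numbers $a_i$ with the following property. At no $x\in M_\lambda$ do $n+2$ of the functions $\ell_i$ with $|x-p_i|\leq3$ take values within $\eta$ of one another.

Choose the $a_i$ independently and uniformly, and fix $n+2$ indices. The relevant part of $M_\lambda$ has an $\eta$-net with $O(\eta^{-n})$ points, and the $\ell_i$ are uniformly Lipschitz there. At each point of the net, the probability that the $n+2$ values agree up to $O(\eta)$ is $O(\eta^{n+1})$. So these indices violate the claim with probability $O(\eta)$. Each such event of positive probability involves a set of centres of diameter at most $6$, and is therefore independent of all but boundedly many of the others. For small $\eta$, the Lov\'asz local lemma \cite[Chapter 5]{AS16} proves the claim.

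\emph{Step 2: limits.}
Let $\lambda\to\infty$, and translate horizontally so that a chosen point of $S$ lies over $0$. Along a subsequence, $M_\lambda$ converges smoothly to an $n$-plane $L$, and the $(p_i,a_i)$ converge on bounded sets. The limit $X_\infty=L\times(0,\infty)$ is totally geodesic and orthogonal to all the limiting hemispheres. These cut out a locally finite polyhedron in $X_\infty$. Its proper faces are compact, so each has a vertex. By Step 1, exactly $n+1$ hemispheres pass through each vertex, and their normals are independent. Such transverse intersections persist for large $\lambda$.

Arguing by contradiction, we obtain $c>0$ such that the following holds for all large $\lambda$ and all $z$ within $c$ of $S$. The hemispheres within distance $c$ of $z$ have normals with Gram matrix at least $c\cdot\mathrm{Id}$. Moreover, they all pass through a \emph{vertex}, that is, a point of $S$ lying on $n+1$ hemispheres.

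Let $\cG$ be the set of faces of $\cP$ that meet $X_\lambda$. If $G$ is cut out by hemispheres $H_j$ close to $z$, then $\sinh d_G(z)$ is uniformly comparable to $\max_j|\ip z{e_j}|$. So $(*)$ holds on the $c$-neighbourhood of $S$, with $G'=G\cap H_i$ and a uniform constant $C$. Fix a small $\theta$ as in Lemma \ref{l:select}. Let $U$ be the $\delta$-neighbourhood of $S$, where $\delta<c$ and $\delta^2\leq\theta_*$. Comparison with a nearby facet shows that $\cP$ is not competitive on $U$. The partition of unity $\phi_G$ has uniformly bounded derivatives of every order on $U$.

\emph{Step 3: making the submanifold cylindrical.}
For each proper face $G\in\cG$, choose a vertex in $G$. Let $L_G\subset\RR^{N+1,1}$ be the $(n+2)$-dimensional subspace spanned by this vertex and the normals of the hemispheres through it. Then $E_G\subset L_G$. Let $\Pi_G$ be the orthogonal projection onto $L_G^\perp$, and put
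\[
\mathcal A(z)=\sum_G\phi_G(z)\Pi_G,\qquad z\in\widehat U.
\]
In any limit as in Step 2, the subspaces $L_G$ of the nearby faces converge to the span of $\widehat X_\infty$. So $\mathcal A$ converges smoothly to the projection $\Pi_\infty$ onto the orthogonal complement of this span. For large $\lambda$, we may therefore define $\Pi(z)$ as the spectral projection of $\mathcal A(z)$ for the eigenvalues near $1$. It also converges smoothly to $\Pi_\infty$.

Consider the set $\{z\in U:\Pi(z)z=0\}$. Since $\Pi_\infty$ is injective on the range of $\Pi(z)$, its equation is equivalent to $\Pi_\infty\Pi(z)z=0$. This converges smoothly to the regular equation $\Pi_\infty z=0$ of $X_\infty$. Hence, over the $\delta/2$-neighbourhood of $S$ in $X_\lambda$, the set is a normal graph $X$ whose $C^2$ norm tends to zero. In particular the second fundamental form of $X$ tends to zero, and $X\cap\partial\cP$ is compact.

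Near a point of $U\cap H_i$, only faces $G\subset H_i$ contribute to $\mathcal A$, by Lemma \ref{l:select}. Thus $\mathcal A(z+se_i)=\mathcal A(z)$ and $\mathcal A(z)e_i=0$. The same identities hold for $\Pi$, so $X$ is cylindrical along $\cP$.

Finally, on $X_\lambda$ the field $-\partial_h$ points out of every facet along $S$, with a uniform angle. Transported to $X$ by the graph map, it still points strictly out of every facet. Its orbits are parametrized by $M_\lambda$, and each crosses $X\cap\partial\cP$ exactly once. Hence $\sd(X\cap\cP)$ is diffeomorphic to $M$.\qed

\section{Existence of the capped triangle}\label{a:triangle}
We prove Proposition \ref{p:triangle}. Let $\kappa$ be a smooth nonincreasing function on $[0,1]$ that is constant near $0$, positive on $[0,1)$, and vanishes to infinite order at $1$. Solve $\rho''=-a\kappa\rho$ with $\rho(0)=0$ and $\rho'(0)=1$. Take the least $a>0$ for which $\rho'$ has a zero in $[0,1]$. This zero is at $1$, because $\rho'$ decreases strictly while $\rho>0$. After rescaling, we obtain a cap $dr^2+\rho(r)^2d\vartheta^2$, $0\leq r\leq R$, where $\rho$ is concave and $\rho-1$ vanishes to infinite order at $R$.

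Put $R_1=R+8nR$. Extend $\rho$ smoothly so that, for some $R_2>R_1$, we have $\rho''>0$ on $(R,R_2)$, $\rho'=3/4$ on $[R_2,\infty)$, and
\begin{equation}\label{e:collar}
\rho(R+s)\leq2-\rho\bigl(R-\tfrac s{8n}\bigr)\qquad\text{for }0\leq s\leq8nR.
\end{equation}
This is possible because the right side is strictly convex in $s$ and agrees with $1$ to infinite order at $s=0$. Let $O'=\{r<R\}$ and $O=\{r<R_1\}$.

Consider a unit speed geodesic that enters $O'$. It has Clairaut constant $c\in[0,1)$, and it is symmetric about its turning point $r=R-s_c$, where $\rho=c$. Its radial speed is $|\dot r|=\sqrt{\rho^2-c^2}/\rho$. In the cap, concavity gives
\[
|\dot r|\geq\sqrt{\rho-c}\geq\sqrt{(1-c)(r-R+s_c)/s_c}.
\]
So it spends at most $4s_c/\sqrt{1-c}$ in $\overline{O'}$. For $R\leq r\leq R+8ns_c$, inequality \eqref{e:collar} gives $\rho-c\leq2(1-c)$, and hence $|\dot r|\leq2\sqrt{1-c}$. The geodesic thus spends at least $8ns_c/\sqrt{1-c}$ in $O\setminus O'$. This proves (2).

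The region $r\geq R_2$ is the complement of a disc in the flat cone of angle $3\pi/2$. View this cone as three quadrants, and take a large square at the apex in each of them. Their boundary cuts out a right-angled triangle $\sT$. It remains to make its flat part $F$ negatively curved.

Choose a smooth function $w$ on $\sT$ that is positive inside and zero on $\partial\sT$. We require that near each corner it equals the product of the distances to the two sides, and that it has no other critical points in $F$. Then $|\nabla w|^2\geq c'w$ on $F$ for some $c'>0$. The function $u=e^{-a/w}$ vanishes to infinite order on $\partial\sT$, and
\[
\Delta u=aw^{-4}u\bigl((a-2w)|\nabla w|^2+w^2\Delta w\bigr).
\]
For large $a$ this is positive on $F\setminus\partial\sT$, and hence on $\{r\geq R_3\}\setminus\partial\sT$ for some $R_3\in(R_1,R_2)$. Let $\chi$ be a cutoff equal to $0$ for $r\leq R_1$ and to $1$ for $r\geq R_3$. Multiply the metric by $e^{2\eps\chi u}$. Since the original curvature is negative on the compact annulus $R_1\leq r\leq R_3$, the new metric satisfies (1) for small $\eps>0$. It is straight and right-angled, and it is unchanged on $O$.\qed

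\end{document}
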